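\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\ov}{\overline}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\oCP}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\cs}{cs}

\title[The Whitehead double of the figure-eight knot]{The flip involution, the Chern--Simons filtration, and the Whitehead double of the figure-eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the untwisted Whitehead double of the figure-eight knot is not smoothly slice, and that it has infinite order in the smooth concordance group. Following an idea of Alfieri, Dai, Mallick and Taniguchi, we combine an involution with the critical values of the Chern--Simons functional. Our involution is the flip symmetry of singular instantons. It allows us to use a reducible connection on an indefinite orbifold, where a mod $2$ constraint coming from a spin structure conflicts with a gap in the Chern--Simons values of $1/3$-surgery on the figure-eight knot.
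\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ and let $\Wh(K)$ be its untwisted Whitehead double, with either clasp. Since $\Wh(K)$ has Alexander polynomial one, it is topologically slice by work of Freedman \cite{FQ}. A long-standing conjecture predicts that $\Wh(K)$ is smoothly slice only if $K$ is \cite[Problem 1.38]{Ki}; see \cite{MS} for a recent discussion. The conjecture has been confirmed under various positivity hypotheses. For instance, the positive double is not slice if $K$ is nontrivial and strongly quasipositive \cite{Ru}, or if $\tau(K)>0$ \cite{He}. See \cite{CG,HK,HP,NST} for results obtained from Yang--Mills theory.

The figure-eight knot has order two in the concordance group and satisfies no such hypothesis. Whether its double is slice has remained open. Cochran, Harvey and Horn explained the difficulty by showing that this double lies in every term of their bipolar filtration \cite[Corollary 3.7]{CHH}, and they singled it out as a knot whose detection would require new invariants. The purpose of this paper is to settle this case.

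\subsection{Statement of results}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $J$ be the positive or negative untwisted Whitehead double of the figure-eight knot. For every $n\geq1$, the connected sum of $n$ copies of $J$ bounds no smoothly embedded disk in any integer homology $4$-ball. In particular, $J$ is not smoothly slice, and it has infinite order in the smooth concordance group.
\end{thm}

Thus Whitehead doubling sends an element of order two to an element of infinite order. One cannot allow rational homology balls in Theorem~\ref{thm:main}, since the figure-eight knot is rationally slice and hence so is $J$.

\subsubsection{Surgeries and the Chern--Simons filtration}
Our starting point is the work of Alfieri--Dai--Mallick--Taniguchi on corks \cite{ADMT}, which builds on \cite{Da,NST}. They study mod $2$ instanton cycles containing the reducible connection, and keep track of both an involution and the Chern--Simons filtration. Their nontriviality statements originate in the Donaldson invariant of $K3\#\oCP$, and are propagated along the negative-definite cobordisms between $1/m$-surgeries on a knot. We follow the same plan with a different involution.

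Let $Y_m$ be $1/m$-surgery on the figure-eight knot. There is a flat connection $\beta$ on $Y_2$ whose Chern--Simons value lies between $0$ and $1/16$, whereas $Y_3$ has no such connection. Given a suitable filling of $Y_2$, consider the mod $2$ count of instantons asymptotic to $\beta$. We show that this count takes one value if the filling is spin, and the other value if the filling factors through the standard cobordism from $Y_3$ to $Y_2$. From a slice disk for a multiple of $J$, we construct an orbifold filling of each kind and prove that their counts agree.

\subsubsection{Comparison to other invariants}
The knot $J$ bounds null-homologous disks in definite manifolds of both signs, so $\tau$, $s$ and $\epsilon$ vanish on it. The obstructions from Casson--Gordon invariants and from $d$-invariants of branched covers vanish as well \cite{CHH}. Our obstruction survives because it is sensitive to spin structures. Cables of the figure-eight knot have been obstructed using the branching involution in Heegaard Floer theory \cite{DKMPS} and in real Seiberg--Witten theory \cite{KPT}. Unlike those arguments, ours depends on numerical inequalities between Chern--Simons values. A singular instanton version of \cite{ADMT} for strongly invertible knots appears in \cite{DMT}; we use no symmetry of $J$.

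\subsubsection{Instanton-theoretic aspects of the argument}
Our fillings have $b^+=1$, so the reducible connection is obstructed. What makes it usable is that the branched double cover also has $b^+=1$. After we divide by the flip involution of Kronheimer--Mrowka \cite{KM93}, the gluing parameter at the reducible is $\RP^2$ and the obstruction bundle is the nontrivial real line bundle. The reducible therefore still contributes mod $2$. For other uses of mod $2$ instanton theory on indefinite manifolds, see \cite{Fr,DLM}.

The spin structure enters through a version of Donaldson's class $u_1$ \cite{Do86}. Its behavior on odd manifolds (Lemma~\ref{lem:odd}) is a relative form of the constraint of Akbulut--Mrowka--Ruan \cite{AMR}. Floer theories involving $u_1$ go back to Fukaya, Furuta and Ohta (see \cite{Sa}), and their relevance to equivariant questions is suggested in \cite[Section 7.2]{ADMT}. The class $u_1$ is not preserved by the flip, and we replace it with the second Stiefel--Whitney class of a flat dihedral bundle. The use of small action to control compactness is due to Furuta \cite{Fu} and Fintushel--Stern \cite{FS90}. Cobordisms which split off a surgery on the companion of a satellite were used in \cite{HK,HP}.

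\medskip
\noindent\textbf{Organization.} Section~\ref{sec:2} constructs the relevant manifolds and orbifolds, and Section~\ref{sec:3} computes their Chern--Simons values. Section~\ref{sec:4} sets up the moduli spaces and the cohomology classes that we evaluate on them. In Section~\ref{sec:5} we extract a nonvanishing statement from the Donaldson invariant. Theorem~\ref{thm:main} is proved in Section~\ref{sec:6}.

\section{Background and definitions}\label{sec:2}

From now on, $K$ is the figure-eight knot. A manifold with a codimension-two submanifold is regarded as an orbifold with cone angle $\pi$. We write $\chi$ for the real local system whose holonomy is $-1$ raised to the linking number with the singular set. Homology with coefficients in $\chi$ is the anti-invariant part of the real homology of the branched double cover. We write $b^+_\chi$ for the corresponding positive index.

\subsection{The Whitehead pattern}

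Write $S^3=E\cup_TV$, where $V$ is a tubular neighborhood of $K$. Let $\mu$ and $\lambda$ be the meridian and Seifert longitude on the torus $T$, and let $P\subset V$ be the Whitehead pattern, with meridian $b$. Then $V\setminus P$ is the complement of the Whitehead link, and $\lambda$ is a meridian of its other component. For one choice of clasp, the two-bridge presentation of this link group reads
\begin{equation}\label{eq:group}
\pi_1(V\setminus P)=\langle b,\lambda\mid[\lambda,\mu]=1\rangle,\qquad \mu=[b,\lambda][b^{-1},\lambda],
\end{equation}
where $[g,h]=ghg^{-1}h^{-1}$. The other clasp replaces $\mu$ by $\mu^{-1}$. Since $K$ is amphichiral, its two doubles are mirror images. We may therefore fix the clasp for which \eqref{eq:group} holds, and let $J$ be the resulting double. Note that \eqref{eq:group} gives
\begin{equation}\label{eq:kernel}
\mu+4\lambda=0\quad\text{in }H_1(V\setminus P;\chi).
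\end{equation}

Let $V_m$ be the solid torus with boundary $T$ and meridian $c_m=\mu+m\lambda$, inducing the same orientation on $T$ as $V$ does. Define
\[
Y_m=E\cup V_m=S^3_{1/m}(K)\qquad\text{and}\qquad Q_m=(-V_m\cup V,\,P).
\]

\begin{lem}\label{lem:spherical}
For $m\in\{2,3,-2\}$, the orbifold $Q_m$ is spherical.
\end{lem}

\begin{proof}
The orbifold group is $\langle b,\lambda\mid b^2,\ [b,\lambda]^2\lambda^m\rangle$. The elements $p=b\lambda b$ and $q=\lambda^{-1}$ generate the fundamental group of the branched double cover, with relations $p^m=q^m=(pq)^2$. The element $p^m$ is central, and the quotient by it is the finite triangle group $(|m|,|m|,2)$. By Schur's theorem, the commutator subgroup is finite. The abelianization has order $|m(m-4)|$, so the whole group is finite. The claim follows from geometrization; see \cite{DL}.
\end{proof}

\subsection{Cobordisms}

Attach a $2$-handle to $[0,1]\times S^3$ along $c_m\subset T$, with the framing given by $T$. The new boundary is the connected sum of $Y_m$ and $Q_m$. Adding a $3$-handle gives an orbifold cobordism
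\[
W_m\colon(S^3,J)\to Y_m\sqcup Q_m
\]
with singular set $[0,1]\times J$. Attaching the same $2$-handle to $Y_{m+1}$ instead gives a cobordism $C_m\colon Y_{m+1}\to Y_m$. This is the cobordism of \cite[Section 2.2]{ADMT}; it is simply connected and has intersection form $(-1)$. We abbreviate $C=C_2$.

\begin{lem}\label{lem:square}
There is a cobordism $Z\colon Q_2\to Q_3$, consisting of one $2$-handle attached away from $P$, such that $W_2\cup_{Q_2}Z\cong W_3\cup_{Y_3}C$.
\end{lem}

\begin{proof}
Place $c_2$ on $T$ and $c_3$ on a parallel torus just inside $V$, and attach $2$-handles along both with the surface framings. The new boundary is $Y_2\#(-V_2\cup V_3)\#Q_3$. The middle summand is $S^3$, since $c_2$ and $c_3$ have distance one. Add a $3$-handle to separate $Y_2$ from $Q_3$. The two decompositions come from the two orders in which the $2$-handles can be attached.
\end{proof}

\subsection{Fillings of the surgeries}

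Performing $1/m$-surgery on either component of the Whitehead link turns the other into a twist knot $K_m$. Choose the chirality for which $K_1$ is the right-handed trefoil. Then $K_{-1}=K$, and $K_{-2}$ is the stevedore knot. Surgery on both components shows that
\[
Y_m=S^3_{-1}(K_m).
\]
In particular $Y_1=\Sigma(2,3,7)$, oriented as the link of a singularity. Since $K_{-2}$ is slice, $Y_{-2}$ bounds a contractible manifold \cite{Go}. Fix a contractible $\Delta$ with
\[
\partial\Delta=-Y_{-2}=Y_2.
\]
Let $N_m$ be the trace of $(-1)$-surgery on $K_m$, and let $s$ denote a generator of $H_2(N_m)$.

\begin{lem}\label{lem:blowup}
We have $N_{m+1}\cup C_m\cong N_m\#\oCP$. Up to sign, this identifies the two classes $s$ and sends the generator of $H_2(C_m)$ to the exceptional class.
\end{lem}

\begin{proof}
Attach the handle of $C_m$ before the handle of $N_{m+1}$. It then forms the cobordism from $1/(m+1)$-surgery to $1/m$-surgery on an unknot, which is $([0,1]\times S^3)\#\oCP$. The remaining handle is attached along $K_m$. Its framing and homology class are as claimed because the Whitehead link has linking number zero.
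\end{proof}

\subsection{Orbifolds associated to a slice disk}\label{sec:orb}

Suppose that the sum of $n$ copies of $J$ bounds a smooth disk in an integer homology ball. Attach $3$-handles along the connected sum spheres, extending the disk by a band in each. This gives an orbifold $W$ bounded by $n$ copies of $(S^3,J)$, whose singular set is a connected planar surface. For $m=2,3$, define
\[
X_m=W\cup W_m\cup\bigsqcup_{n-1}\bigl(W_{-2}\cup_{Y_{-2}}\Delta\bigr).
\]
The boundary of $X_m$ consists of $Y_m$, $Q_m$, and $n-1$ copies of $Q_{-2}$. By Lemma~\ref{lem:square}, we may also define
\begin{equation}\label{eq:Xprime}
X'=X_2\cup_{Q_2}Z=X_3\cup_{Y_3}C.
\end{equation}
In each case the singular set is a connected planar surface, which we denote by $F$.

\begin{lem}\label{lem:top}
Let $X$ be $X_2$, $X_3$ or $X'$. Then:
\begin{enumerate}
\item $H_1(X\setminus F;\Z)\cong\Z$ is generated by a meridian, and $H_1(X;\chi)=0$.
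\item $b^+(X)=1$ and $b^+_\chi(X)=0$.
\end{enumerate}
Moreover, the manifold underlying $X_2$ is spin, and $Z$ has $b_1=b^+=0$ with coefficients in both $\R$ and $\chi$.
\end{lem}

\begin{proof}
The branched double cover of a homology ball along a disk is a rational homology ball. Hence $H_1(W;\chi)=H_2(W;\chi)=0$. Also $H_1(W\setminus F;\Z)$ is freely generated by a meridian. The curves $c_m$ have linking number zero with $J$, which gives (1).

On $T$, the class $\lambda$ bounds in $E$ and $\mu$ bounds in $V$, so the surface framing of $c_m=\mu+m\lambda$ has self-linking number $m$. With coefficients in $\chi$, the class that bounds in $V$ is $\mu+4\lambda$, by \eqref{eq:kernel}. Writing $c_m=(\mu+4\lambda)+(m-4)\lambda$, we see that the twisted self-linking number is $m-4$. The ordinary and twisted intersection forms of $X_m$ are therefore
\[
(m)\oplus(-2)^{\oplus(n-1)}\qquad\text{and}\qquad(m-4)\oplus(-6)^{\oplus(n-1)}.
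\]
This proves (2) for $X_2$ and $X_3$. Since $H_1(X_2;\Z)=0$ and its form is even, $X_2$ is spin. The cobordism $C$ is negative definite and $\chi$ is trivial on it, so (2) holds for $X'$. Comparing the two decompositions in \eqref{eq:Xprime} gives $b^+(Z)=b^+_\chi(Z)=0$. Finally, $Z$ has finite orbifold fundamental group by Lemma~\ref{lem:spherical}.
\end{proof}

\section{Chern--Simons values}\label{sec:3}

We identify $SU(2)$ with the unit quaternions. On an orbifold, a \emph{connection} means a singular $SU(2)$-connection with holonomy parameter $1/4$ \cite{KM93}. Its meridional holonomy is conjugate to $\bi$, and its adjoint is an orbifold $SO(3)$-connection. The \emph{flip involution} $\iota$ is given by tensoring with $\chi$; it does not change the adjoint connection. The \emph{action} of a connection on a $4$-dimensional space is
\[
\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A).
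\]
It is nonnegative if $A$ is anti-self-dual (ASD).

We write $\theta$ for the trivial connection on $Y_m$, and also for the flat connection on $Q_m$ with $b\mapsto\bi$ and $\lambda\mapsto1$. Let $M$ be either $E$ or $-(V,P)$, so that $M\cup V_m$ is $Y_m$ or $-Q_m$. For a flat connection $\rho$ on $M\cup V_m$, let $\cs(\rho)$ be the action of a connection on $\R\times(M\cup V_m)$ running from $\theta$ to $\rho$. This is defined modulo $1$ on $Y_m$ and modulo $1/2$ on $-Q_m$. Note that in the second case, $\cs(\rho)$ is the action of a connection on $\R\times Q_m$ running \emph{from $\rho$ to $\theta$}.

We use the following formula of Kirk and Klassen \cite{KK90,KK93}. Let $\rho_t$ be a piecewise smooth path of flat connections on $M$ with $\rho_t(\mu)=e^{2\pi\bi x(t)}$ and $\rho_t(\lambda)=e^{2\pi\bi y(t)}$. If $y(0)=0$ and $x(1)+my(1)\in\Z$, then
\begin{equation}\label{eq:KK}
\cs(\rho_1)\equiv c+m\,y(1)^2+2\int y\,dx,
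\end{equation}
where $c$ is the Chern--Simons invariant of $\rho_0$ on the filling of $M$ along $\lambda$. The proof is an application of Stokes' theorem in which the only boundary term comes from $T$, so it is unaffected by the singular set. The overall sign depends on conventions. To fix it, take $M=-V$ with no singular set. An abelian connection with holonomy $y=k/m$ extends over the disk bundle of Euler number $m$ with action $-k^2/m$. On the reversed boundary we thus have $\cs=my^2$, in agreement with \eqref{eq:KK}.

\subsection{Surgeries on the figure-eight knot}

We first recall a calculation of Fintushel and Stern.

\begin{lem}[\cite{FS90}]\label{lem:FS}
The manifold $Y_1=\Sigma(2,3,7)$ has two irreducible flat connections, both nondegenerate. Up to adding multiples of $(1,8)$, connections on $\R\times Y_1$ running from $\theta$ to these have action and index $(-25/168,-2)$ and $(47/168,2)$, respectively.
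\end{lem}

Indeed, in the notation of \cite{FS90} these pairs are $(-e^2/168,\,-3-R(e))$ for $e=5$ and $e=11$, where $R(5)=-1$ and $R(11)=3$.

Chern--Simons invariants of surgeries on $K$ were studied in \cite{KK90}. We derive the bounds that we need by hand.

\begin{prop}\label{prop:Y}
All flat connections on $Y_2$ and $Y_3$ are nondegenerate. Moreover:
\begin{enumerate}
\item Exactly two nontrivial flat connections on $Y_2$ have a Chern--Simons value in $[0,1/2]$. Denoting them by $\beta$ and $\alpha$, we have
\[
0<\cs(\beta)<\tfrac1{16}\qquad\text{and}\qquad\tfrac15<\cs(\alpha)<\tfrac14.
\]
\item The Floer gradings of $\alpha$ and $\beta$ have the same parity.
\item No nontrivial flat connection on $Y_3$ has a Chern--Simons value in $[0,1/16]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t=2\cos2\pi x$ be the trace of $\mu$, and let $z$ be the trace of the product of the two standard meridional generators. The irreducible characters of $\pi_1(E)$ are cut out by Riley's equation \cite{Ri}
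\[
z^2-(1+t^2)z+2t^2-1=0.
\]
This is a smooth curve, and the discriminant in $z$ is $(t^2-1)(t^2-5)$. The $SU(2)$-characters form the real oval lying over $|t|\leq1$. The longitude satisfies
\[
2\cos2\pi y=t^4-5t^2+2,\qquad\sin2\pi y=\pm(2z-1-t^2)\sin4\pi x,
\]
with a fixed sign. The oval is thus the union of two arcs
\[
x=\tfrac14\pm g(y),\qquad|y|\leq\tfrac12,
\]
where $g$ is the odd function defined by $r=2\pi g(y)\in[-\pi/6,\pi/6]$ and
\[
\sin\pi y=\sin r\,\sqrt{5-w},\qquad w=4\sin^2r\in[0,1].
\]
We have $\sin2r=\sin r\sqrt{4-w}$ and $\sin3r=(3-w)\sin r$, while $4-w\leq5-w\leq(3-w)^2$. Hence $2r\leq\pi y\leq3r$ for $y\geq0$. That is,
\begin{equation}\label{eq:g}
y/6\leq g(y)\leq y/4\qquad\text{for }0\leq y\leq\tfrac12.
\end{equation}
Differentiating gives $g'=\sqrt{(1-w)(5-w)}/(10-4w)$, so $0\leq g'<1/2$.

For $m\geq1$, the function $x+my$ therefore has positive derivative along each arc. The irreducible flat connections on $Y_m$ are the points where it equals an integer $k$. These are transverse zeros on a smooth curve, with $\rho(\mu)$ noncentral, so they are nondegenerate by the Mayer--Vietoris sequence. On each arc, the values that occur are $k=0$ for $m=1$, $k=0,1$ for $m=2$, and $k=-1,0,1$ for $m=3$.

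Integrating by parts in \eqref{eq:KK}, we obtain $\cs\equiv c_\pm+\Phi_\pm$, where $\Phi_\pm$ is the value at our connection of
\[
2(k-\tfrac14)y-my^2\mp2\int_0^yg.
\]
This function is concave, and its critical point is given by $x+my=k$. Thus $\Phi_\pm$ is its maximum on $[-1/2,1/2]$. By \eqref{eq:g}, the function lies between two quadratics. In all of our cases these attain their maxima in $[-1/2,1/2]$, and so
\begin{equation}\label{eq:bounds}
\frac{(k-\frac14)^2}{m+\frac14}\leq\Phi_+\leq\frac{(k-\frac14)^2}{m+\frac16},\qquad
\frac{(k-\frac14)^2}{m-\frac16}\leq\Phi_-\leq\frac{(k-\frac14)^2}{m-\frac14}.
\end{equation}

It remains to find $c_\pm$. At $y=0$ the representation is binary dihedral with image of order $20$, so $c_\pm\in\frac1{20}\Z$. For $m=1$ we have $\Phi_+\in[\frac1{20},\frac3{56}]$ and $\Phi_-\in[\frac3{40},\frac1{12}]$. The only way to match the two values in Lemma~\ref{lem:FS} is $c_+\equiv-1/5$ and $c_-\equiv1/5$. Now \eqref{eq:bounds} places the Chern--Simons values in the following intervals, whose endpoints have been rounded outwards.
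\[
\begin{array}{c|ccc}
&k=-1&k=0&k=1\\\hline
Y_2,\ +&&[-0.173,-0.171]&[0.050,0.060]\\
Y_2,\ -&&[0.234,0.236]&[0.506,0.522]\\
Y_3,\ +&[0.280,0.294]&[-0.181,-0.180]&[-0.027,-0.022]\\
Y_3,\ -&[0.751,0.769]&[0.222,0.223]&[0.398,0.405]
\end{array}
\]
This proves (1) and (3). The Casson invariant of $Y_2$ is $\pm2$. By \cite{Ta}, it is half the count of the four irreducible flat connections, with signs given by the parities of their gradings. All four signs must agree, which proves (2).
\end{proof}

From now on, $\cs(\alpha)$ and $\cs(\beta)$ denote the real numbers in Proposition~\ref{prop:Y}(1).

\subsection{The spherical orbifolds}

Flat connections on a spherical orbifold are automatically nondegenerate.

\begin{prop}\label{prop:Q}
Let $m\in\{2,3,-2\}$. Every flat connection on $Q_m$ has $\cs\equiv0$ or $1/3$ modulo $1/2$, apart from two irreducible connections $\zeta_\pm$. These are interchanged by $\iota$, and
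\[
\cs(\zeta_\pm)\equiv\tfrac1{16},\ \tfrac1{48},\ \tfrac5{16}\qquad\text{for }m=2,\ 3,\ -2,\text{ respectively}.
\]
Consequently, suppose that a broken trajectory on $\R\times Q_m$ ends at $\theta$ and has total action in $(0,1/4)$. Then $m\neq-2$, and it consists of a single trajectory starting at $\zeta_+$ or $\zeta_-$.
\end{prop}

\begin{proof}
Up to conjugation, a representation of \eqref{eq:group} with $b$ traceless has $\lambda=e^{2\pi\bi y}$ and $b=\bi\sin a+\bj\cos a$, with $0\leq y\leq1/2$ and $|a|\leq\pi/2$. Since $b^{-1}=-b$, we have $\mu=[b,\lambda]^2$. If $[b,\lambda]$ commutes with $\lambda$, then $b\lambda b^{-1}=\lambda^{\pm1}$. Otherwise, $\mu$ commutes with $\lambda$ only when $\mu=-1$, that is, when
\[
\operatorname{Re}[b,\lambda]=\cos^22\pi y-\sin^22\pi y\cos2a=0.
\]
This gives three families:
\begin{enumerate}
\item abelian representations, with $x=0$;
\item dihedral representations, with $a=0$ and $x=-4y$;
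\item representations with $x=-1/2$, $\cos2a=\cot^22\pi y$ and $1/8\leq y\leq3/8$.
\end{enumerate}
The first two families start at $\theta$ when $y=0$, and the third meets the second at $y=1/8$. We apply \eqref{eq:KK} with $c=0$. At the points where $x+my\in\Z$, the Chern--Simons values are respectively
\[
my^2,\qquad(m-4)y^2,\qquad my^2-\tfrac1{16}.
\]
For our values of $m$, the first two are $0$ or $1/3$ modulo $1/2$. In the third family we must have $y=1/4$ if $m=\pm2$ and $y=1/6$ if $m=3$, which gives the stated values. There are then two solutions $\pm a\neq0$. They are irreducible and not conjugate, and they are interchanged by $b\mapsto-b$.

For the last claim, consider the flat connections other than the endpoint that occur along the broken trajectory. The actions from these to the endpoint are distinct numbers in $(0,1/4)$. Only $\zeta_\pm$ can supply such a number, and only when $m\neq-2$.
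\end{proof}

\section{The analytic construction}\label{sec:4}

\subsection{Moduli spaces}\label{sec:moduli}

We use instanton moduli spaces with cylindrical ends as in \cite{Do02}, and their singular counterparts as in \cite{KM93,KM11,DS}. A star denotes the result of attaching cylindrical ends. Weighted Sobolev spaces are used at reducible limits, and moduli spaces are unframed. All counts are taken mod $2$.

Give each $Q_m$ its round metric. Then $\R\times Q_m$ is conformally flat with positive scalar curvature, so all of its trajectories are regular by the Weitzenb\"ock formula. On $Y_2$, fix a small holonomy perturbation which vanishes near the flat connections, creates no critical points, and makes all trajectories regular. For $\gamma\in\{\alpha,\beta\}$, let $M(\theta,\gamma)$ be the space of trajectories of action $\cs(\gamma)$, and let $d(\gamma)$ be its formal dimension. Let $M(\beta,\alpha)$ be the space of trajectories of action $\cs(\alpha)-\cs(\beta)$. We write $\breve M$ for the quotient by translation.

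Let $X$ be one of the orbifolds of Section~\ref{sec:orb}. By Lemma~\ref{lem:top}, there is a map $\phi\colon X^*\setminus F\to\R/2\pi\Z$ which is an angular coordinate near $F$, is translation-invariant on the ends, and vanishes on the nonsingular end. The flat connection
\[
\Theta=d+\tfrac14\bi\,d\phi
\]
has limit $\theta$ on every end. By the \emph{extended stabilizer} of a connection, we mean the automorphism group of its adjoint $SO(3)$-connection. For $\Theta$ this is a copy of $O(2)$, generated by the constants in $U(1)$ and by
\[
f=\bj\,e^{\bi\phi/2}.
\]
Note that $f$ is single-valued only as a map to $SO(3)$. Acting by $f$ realizes the flip.

The adjoint bundle of $\Theta$ is $\R\bi\oplus\chi\oplus\chi$. By Lemma~\ref{lem:top}, the deformation complex has
\begin{equation}\label{eq:Theta}
H^0_\Theta=\R,\qquad H^1_\Theta=0,\qquad H^+_\Theta=H^+(X)\otimes\R\bi\cong\R.
\end{equation}
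Thus $\Theta$ has index $-2$, and $O(2)$ acts on $H^+_\Theta$ by the determinant.

For $X=X_2$ or $X'$, let $\B(X;\gamma)$ be the space of gauge equivalence classes of connections whose topological type is that of $\Theta$ followed by a path from $\theta$ to $\gamma$ of action $\cs(\gamma)$. The limit on each singular end is $\theta$. Let $M(X;\gamma)\subset\B(X;\gamma)$ be the moduli space. By additivity of the index, its formal dimension is
\begin{equation}\label{eq:dim}
-2+3+d(\gamma)=d(\gamma)+1.
\end{equation}
Since $Y_2$ is a homology sphere and $\gamma$ is irreducible, the adjoint of $\gamma$ has no nontrivial automorphisms. Hence $\iota$ acts freely on $\B(X;\gamma)$. We denote the quotients by $\ov\B$ and $\ov M$, and let
\[
\xi\in H^1(\ov\B(X;\gamma);\Z_2)
\]
be the class of this double cover.

A bubble has action at least $1$, or at least $1/2$ if it lies on $F$. The moduli spaces above have action less than $1/4$. Any sequence in them therefore has a subsequence converging to a broken solution of the same total action. The same holds if the metric varies in a compact family or a neck is stretched. We take all perturbations small enough that every piece of such a limit has nonnegative action.

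\subsection{Perturbations}

We have no control over the fundamental group of the slice disk complement, so there may be flat connections other than $\Theta$. We deal with them as follows.

\begin{lem}\label{lem:pert}
For $X=X_2$ or $X_3$, there is an arbitrarily small $\iota$-invariant perturbation of the ASD equation for which the solutions of action zero with all limits $\theta$ are:
\begin{enumerate}
\item the connection $\Theta$, with cohomology as in \eqref{eq:Theta}; and
\item finitely many connections $A$ with extended stabilizer $\Z_2$ and $H^1_A=0$, such that $\Z_2$ acts by $-1$ on $H^+_A\cong\R^2$.
\end{enumerate}
We may further arrange that the moduli spaces on $X_2$ with irreducible limit on $Y_2$ are regular. Such moduli spaces on $X'$ can also be made regular $\iota$-invariantly, both individually and in one-parameter families.
\end{lem}

\begin{proof}
Choose a compact codimension-zero deformation retract $\Omega$ of $X^*\setminus F$ which contains a collar in the nonsingular end. Take a smooth $SO(3)$-connection on $\Omega$ and a small ball in the Coulomb slice through it. Take a smooth map from this ball to a finite-dimensional space of smooth adjoint-valued $2$-forms, supported in the interior of $\Omega$ and away from the collar. We require the map to have bounded derivatives, to be equivariant for the stabilizer, and to vanish near the boundary of the ball. Extend it by $SO(3)$ gauge equivariance and by zero, and add its self-dual part to the equation. We use rapidly convergent sums of such terms. They are $\iota$-invariant, since they depend only on the adjoint connection. They are uniformly bounded, are smooth in Coulomb gauge, and have compact linearization, so the usual Fredholm and compactness theory applies.

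By unique continuation, a nonzero element of the cokernel at a solution pairs nontrivially with one of the allowed $2$-forms. The Sard--Smale theorem therefore gives regularity at all solutions whose restriction to $\Omega$ has trivial extended stabilizer. It suffices here to use terms supported among such connections. This covers every solution with irreducible limit on $Y_2$: an automorphism over the collar would extend along the end by unique continuation for the gradient flow, and would then fix the limit. The regularity claims follow.

Now consider the compact space of flat connections with all limits $\theta$. Each has index $-2$. Suppose that one of them, with holonomy $\rho$, has a nontrivial element $z$ in its extended stabilizer. By Lemma~\ref{lem:top}(1), $z$ conjugates $\rho$ to either $\rho$ or $\rho\otimes\chi$. If $\rho$ is abelian, then the connection is $\Theta$. Otherwise only the second case is possible, so $\rho$ is binary dihedral and the extended stabilizer is $\{1,z\}$. There are finitely many such $\rho$, because the branched double cover of $X$ has finite first homology.

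Let $A$ be one of these dihedral connections. The subbundle of its adjoint bundle fixed by $z$ is $\chi$, which contributes nothing to $H^1_A$ or $H^+_A$ by Lemma~\ref{lem:top}. Hence $z$ acts by $-1$ on both spaces, and $\dim H^+_A=\dim H^1_A+2$. Any injection $H^1_A\to H^+_A$ is equivariant. Since $H^1_A$ injects into the slice on $\Omega$, such an injection is induced by the derivative of a perturbation which vanishes at $A$. Adding a small multiple of this perturbation gives (2).

After doing this for each $A$, the connections in (1) and (2) are isolated solutions. No other solution of action zero has nontrivial extended stabilizer on $\Omega$. Indeed, such a solution would be close to $\Theta$ or to some $A$. It would then be a nonzero point with nontrivial stabilizer in the Kuranishi chart modelled on the original $H^1$, and there are no such points. The remaining solutions thus form a compact set at which regularity can be achieved. As their index is negative, a generic smaller perturbation removes them.
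\end{proof}

\subsection{Gluing at the reducible}

Let $X=X_2$ or $X_3$. Let $B$ be a compact regular moduli space of dimension at most one, with incoming limit $\theta$ and irreducible outgoing limit, which can be glued to the nonsingular end of $X$. We will take $B$ to be $\breve M(\theta,\alpha)$ for $X_2$, and a finite set of instantons on $C$ for $X_3$. Let $\widetilde B\to B$ be the $SO(3)$-bundle of framings at $\theta$.

We recall the obstructed gluing theorem; see \cite[Section 7.2]{DK} and \cite[Chapter 4]{Do02}. Let $A$ be a solution on $X$ with limit $\theta$, stabilizer $\Gamma$ and $H^1_A=0$. For each large gluing length there is a map from $\widetilde B/\Gamma$ to the space of connections. The solutions near $\{A\}\times B$ with this gluing length are the image of the zero set of a section of
\begin{equation}\label{eq:obs}
\widetilde B\times_\Gamma H^+_A\to\widetilde B/\Gamma.
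\end{equation}
The neck is disjoint from $F$, so the singular set plays no role in the construction. Applying the theorem to adjoint connections, with $\Gamma$ the extended stabilizer, describes the quotient by $\iota$. If the glued moduli space is regular then the section is transverse; in the case of a trajectory, we choose a generic gluing length.

The bundle $\widetilde B$ comes from an $SU(2)$-bundle, obtained by dividing only by gauge transformations which tend to $1$ at both ends. A section of the latter gives a trivialization $\widetilde B=B\times SO(3)$. For $A=\Theta$, the base of \eqref{eq:obs} is then $B\times\RP^2$.

\begin{lem}\label{lem:glue}
Modulo $\iota$, the solutions obtained by gluing $B$ to the connections of Lemma~\ref{lem:pert} at a fixed gluing length form a mod $2$ cycle in $\ov\B$. This cycle is homologous to the image of $B\times\RP^1\subset B\times\RP^2$. The class $\xi$ is nonzero on $\RP^1$.
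\end{lem}

\begin{proof}
For $A=\Theta$, the bundle \eqref{eq:obs} is pulled back from the nontrivial line bundle on $\RP^2$. Its zero set is therefore homologous to $B\times\RP^1$. The double cover defining $\xi$ restricts to $SO(3)/SO(2)\to SO(3)/O(2)$. For any other $A$, the base is $B\times SO(3)/\Z_2=B\times L(4,1)$, and the bundle is pulled back from a sum $L\oplus L$ of real line bundles on $L(4,1)$. Its mod $2$ Euler class is $w_1(L)^2$, which vanishes because $w_1(L)$ lifts to a class with $\Z_4$-coefficients. These zero sets are thus null-homologous.
\end{proof}

\subsection{Classes from the spin structure}

Let $g$ be a map from a spin $4$-manifold to $SU(2)$ which is constant outside a compact set on each end. The preimage of a generic point is a closed $1$-manifold with framed normal bundle, and so inherits a spin structure. Let
\[
u(g)\in\Omega_1^{\mathrm{spin}}=\Z_2
\]
be its bordism class. This is invariant under homotopy through such maps, and extends to maps which are only asymptotically constant.

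\begin{defn}
A loop $\ell$ in a trajectory space on $Y_2$ lifts to a path of connections whose endpoints differ by an asymptotically constant gauge transformation $g$ on $\R\times Y_2$. We normalize $g$ to tend to $1$ at $+\infty$, and set $u(\ell)=u(g)$. If $\breve M(\rho,\rho')$ is a closed $1$-manifold, we write $u(\rho,\rho')$ for the sum of $u$ over its components.
\end{defn}

We call a loop in $\B(X_2;\alpha)$ an \emph{end loop} if it is represented by a gauge transformation which is constant away from the $Y_2$-end. The value of $u$ is defined for such a loop. Gluing a fixed connection on $X_2$ to a loop $\ell$ of trajectories produces an end loop with value $u(\ell)$.

\begin{prop}\label{prop:omega}
There is a class $\omega\in H^2(\ov\B(X_2;\alpha);\Z_2)$ such that:
\begin{enumerate}
\item $\omega$ vanishes on every closed orientable surface which lifts to $\B(X_2;\alpha)$.
\item If a torus in $\ov\B(X_2;\alpha)$ has circle factors $\ell$ and $\ell'$, where $\ell$ is the image of an end loop, then $\omega$ takes the value $u(\ell)\,\xi(\ell')$ on it.
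\end{enumerate}
Moreover, $M(X_2;\alpha)$ is orientable.
\end{prop}

\begin{proof}
The space $\B(X_2;\alpha)$ is the quotient of an affine space by the free action of a gauge group $\G$. In the trivialization used to write $\Theta$, the elements of $\G$ are continuous maps $X_2^*\to SU(2)$. They send $F$ into $U(1)$, tend to constants in $U(1)$ on the singular ends, and tend to $1$ on the $Y_2$-end. For $g\in\G$, the preimage of a generic point of the connected set $SU(2)\setminus U(1)$ is a framed link in $X_2^*\setminus F$. Since $X_2$ is spin, this link defines $u(g)\in\Z_2$. It also has a homology class
\[
\nu(g)\in H_1(X_2\setminus F;\Z)=\Z.
\]
Both invariants depend only on the component of $g$.

Since $F$ is planar, every map $F\to U(1)$ which is constant on each end is null-homotopic through such maps. Every component of $\G$ therefore contains an element which equals $1$ outside a compact subset of $X_2^*\setminus F$. We may take this element to be the Pontryagin--Thom map of a framed link. Two such links can be made disjoint, so $u$ and $\nu$ are homomorphisms. By excision and \cite{Do87}, gauge transformations with such support preserve the orientation of the determinant line. This proves orientability.

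Modify $f$ on the $Y_2$-end, where it equals $\bj$, by letting it run from $\bj$ to $1$ along the arc $e^{\bj\psi}$, $0\leq\psi\leq\pi/2$. Then $\ov\B$ is the quotient of our affine space by $\widehat\G=\G\sqcup f\G$, so $\pi_1(\ov\B)=\pi_0(\widehat\G)$. The image of $f^2\in\G$ is an arc, and hence $u(f^2)=0$ and $\nu(f^2)=0$.

Let $g$ be the Pontryagin--Thom map of the framed link $g^{-1}(-1)$. Then $fgf^{-1}$ has the same link, with its framing changed by $\operatorname{Ad}f$. Along a component of the link, $\operatorname{Ad}f$ is a nontrivial loop in $SO(3)$ exactly when $\phi$ has odd degree. Therefore
\[
\nu(fgf^{-1})=\nu(g)\qquad\text{and}\qquad u(fgf^{-1})=u(g)+\nu(g)\bmod2.
\]
It follows that conjugation by $f$ negates the homomorphism $2u+\nu\colon\pi_0(\G)\to\Z_4$. We thus obtain a homomorphism
\[
\pi_0(\widehat\G)\to O(2)
\]
which sends $g\in\G$ to rotation by $\frac\pi2(2u(g)+\nu(g))$ and sends $f$ to a reflection. Let $\mathcal V$ be the associated flat plane bundle over $\ov\B$. Then $w_1(\mathcal V)=\xi$, and we define $\omega=w_2(\mathcal V)$.

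On a surface as in (1), $\mathcal V$ is a flat $SO(2)$-bundle and has Euler number zero. In (2) we have $\nu(\ell)=0$, so the holonomy along $\ell$ is the scalar $(-1)^{u(\ell)}$. On the torus, $\mathcal V$ is then the tensor product of a line bundle $L$ pulled back from $\ell$ and a plane bundle $\mathcal V'$ pulled back from $\ell'$. Hence
\[
w_2(\mathcal V)=w_2(\mathcal V')+w_1(L)w_1(\mathcal V')+w_1(L)^2=w_1(L)w_1(\mathcal V'),
\]
which evaluates to $u(\ell)\,\xi(\ell')$.
\end{proof}

\section{Relation with the Donaldson invariant}\label{sec:5}

This section concerns only nonsingular manifolds, and does not involve the slice disk.

\subsection{Negative-definite fillings}

Let $N$ be a simply connected, negative-definite manifold with boundary $Y_2$, equipped with generic data. For $\gamma\in\{\alpha,\beta\}$, let $M(N;\gamma)$ be the moduli space of action $\cs(\gamma)$. It has dimension $d(\gamma)$. Let $S\subset N$ be a closed, connected, oriented surface dual to $w_2(N)$; if $N$ is spin we take $S$ to be empty. When $d(\gamma)=2$, define
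\[
D_N(\gamma)=\#\bigl(M(N;\gamma)\cap V_S\bigr),
\]
where $V_S$ is a generic divisor representing Donaldson's class $\mu(S)$ and avoiding the trivial connection \cite[Section 5.2]{DK}.

\begin{lem}\label{lem:odd}
If $d(\gamma)=2$, then $\breve M(\theta,\gamma)$ is a closed $1$-manifold and
\[
D_N(\gamma)=
\begin{cases}
u(\theta,\alpha)+\#M(N;\beta)\,u(\beta,\alpha)&\text{if }\gamma=\alpha\text{ and }d(\beta)=0,\\
u(\theta,\gamma)&\text{otherwise}.
\end{cases}
\]
\end{lem}

\begin{proof}
By Proposition~\ref{prop:Y}(1), breaking can occur only at $\theta$ or, if $\gamma=\alpha$, at $\beta$. By Proposition~\ref{prop:Y}(2), we have $d(\beta)\neq1$. Thus $\breve M(\theta,\gamma)$ is compact, and $M(N;\alpha)$ can break at $\beta$ only if $d(\beta)=0$. A break at $\theta$ leaves no action on $N$, where the only flat connection is the trivial one, which is regular. Truncating the ends of $M(N;\gamma)$ therefore gives a compact orientable surface $\Sigma$. Its boundary is $\breve M(\theta,\gamma)$, together with $M(N;\beta)\times\breve M(\beta,\alpha)$ in the first case.

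Up to homotopy, each boundary circle is a family which is constant on $N$ and is clutched by a gauge transformation $g$ equal to $1$ on $N$ and near infinity. The universal bundle $\mathbb E\to\Sigma\times N^*$ is thus trivialized over $\partial\Sigma\times N$ and near infinity. By the definition of $\mu(S)$, its relative second Chern number on $\Sigma\times S$ is $D_N(\gamma)$ mod $2$.

View $\mathbb E$ as a quaternionic line bundle. Choose a generic section which equals $1$ near infinity and equals $(1-t)+tg$ over each boundary circle, parametrized by $t\in[0,1]$. Its zero set is a compact surface $R$ whose boundary is the union of the framed links $g^{-1}(-1)$. It meets $\Sigma\times S$ in $D_N(\gamma)$ points mod $2$.

The manifold $N^*\setminus S$ has a spin structure which does not extend across $S$. Together with a spin structure on $\Sigma$ and the $SU(2)$-structure on the normal bundle of $R$, it gives a spin structure on $R\setminus(\Sigma\times S)$. The induced spin structure on a small circle around each puncture is nonbounding. Since the total boundary is zero in $\Omega_1^{\mathrm{spin}}$, we conclude that $D_N(\gamma)=\sum u(g)$.
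\end{proof}

\begin{lem}\label{lem:K3}
We have $d(\alpha)=2$ and $d(\beta)=0$. Moreover, $D_N(\alpha)=1$ for $N=N_3\cup C$, with any generic data.
\end{lem}

\begin{proof}
The trace of $0$-surgery on the right-handed trefoil is the neighborhood of a cusp fiber in an elliptic $K3$ surface. Let $\varphi$ and $\sigma$ be the classes of a fiber and a section. Blowing up a smooth point of the cusp fiber embeds $N_1$ in $K3\#\oCP$ with $s=\varphi-e_0$, where $e_0$ is the exceptional class. By Lemma~\ref{lem:blowup}, we obtain a decomposition
\[
K3\#3\oCP=N\cup_{Y_2}C_1\cup_{Y_1}N',\qquad b^+(N')=3.
\]
Here $N$ is simply connected, and $H_2(N)$ has a basis consisting of $s$ and a second exceptional class $e_1$. These classes are orthogonal and have square $-1$, so we may take $[S]=s+e_1$.

Consider the $SO(3)$-bundle with $w_2=\sigma+e_0$ and $p_1=-7$. Its moduli space has dimension two, and $w_2$ vanishes on $N\cup C_1$. The degree-zero Donaldson invariant of $K3$ with $w_2=\sigma$ is $\pm1$ \cite[Section 9.1]{DK}, \cite{Kr}. By the blow-up formula \cite{FS96}, our degree-one invariant is $\pm1$ on $e_0$ and zero on $\varphi$ and $e_1$. It is therefore odd on $[S]$.

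Stretch along $Y_2$ and $Y_1$ and apply the pairing formula \cite[Chapters 6 and 7]{Do02}. The divisor $V_S$ excludes the trivial connection on $N$, so the usual dimension count leaves only irreducible limits on the necks. Hence there is a two-dimensional moduli space on $N$, with irreducible limit $\gamma$, which meets $V_S$ in an odd number of points and is followed by an instanton of index zero on $C_1$. By Lemma~\ref{lem:FS}, the two actions sum to $47/168$. Both are nonnegative, so Proposition~\ref{prop:Y}(1) gives $\gamma\in\{\alpha,\beta\}$ and shows that the first action is $\cs(\gamma)$. Thus $d(\gamma)=2$ and $D_N(\gamma)=1$.

On the other hand, $D_\Delta(\gamma)=0$ because $\Delta$ is spin. In the second case of Lemma~\ref{lem:odd}, the value does not depend on the filling. We must therefore be in the first case.
\end{proof}

\subsection{Stretching along $Y_3$}

Since $d(\beta)=0$, the trajectory space $M(\theta,\beta)$ is empty. Let $M(C;\theta,\beta)$ be the moduli space of action $\cs(\beta)$ on $C$, with generic data. It has dimension zero. The next lemma is where we use the gap in the Chern--Simons values of $Y_3$.

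\begin{lem}\label{lem:neck}
The set $M(C;\theta,\beta)$ is finite. Let $U$ be $N_3$ or $X_3$, and stretch $U\cup C$ along $Y_3$. Then every limit of (possibly broken) solutions in $M(U\cup C;\beta)$ consists of a point of $M(C;\theta,\beta)$ and a solution on $U$ of action zero with all limits $\theta$.
\end{lem}

\begin{proof}
Let $\rho$ be a flat connection on $Y_3$ occurring in a limit. The pieces between $\rho$ and $\beta$ have total action in $[0,\cs(\beta)]$, and this action is congruent to $\cs(\beta)-\cs(\rho)$ modulo $1$. Hence $\rho$ has a Chern--Simons value in $[0,\cs(\beta)]$. By Proposition~\ref{prop:Y}(3), $\rho=\theta$, and these pieces carry all of the action. In particular, there are no nonconstant trajectories on $Y_3$ or on the singular ends. A trajectory on $Y_2$ would have to lie in $M(\theta,\beta)=\emptyset$. The same argument shows that $M(C;\theta,\beta)$ is compact.
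\end{proof}

\begin{prop}\label{prop:one}
We have $u(\theta,\alpha)+\#M(C;\theta,\beta)\,u(\beta,\alpha)=1$.
\end{prop}

\begin{proof}
Give $N=N_3\cup C$ a long neck along $Y_3$. The only flat connection on $N_3$ is the trivial one, which is regular. By Lemma~\ref{lem:neck} and gluing, $\#M(N;\beta)=\#M(C;\theta,\beta)$. Now apply Lemmas~\ref{lem:odd} and~\ref{lem:K3}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:6}

Suppose that a positive multiple of $J$ bounds a smooth disk in an integer homology ball, and form $X_2$, $X_3$ and $X'$ as in Section~\ref{sec:orb}. Choose perturbations as in Lemma~\ref{lem:pert}. By \eqref{eq:dim} and Lemma~\ref{lem:K3}, the moduli spaces with limit $\beta$ have dimension one and those with limit $\alpha$ have dimension three. By Proposition~\ref{prop:Q}, no trajectory can break off at any of the $Q_{-2}$-ends, and we do not mention these ends again.

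The space $M(X_2;\beta)$ is compact. Indeed, $M(\theta,\beta)$ is empty, and a trajectory on $Q_2$ would require action $1/16>\cs(\beta)$. We compute the number
\[
\xi[\ov M(X_2;\beta)]\in\Z_2
\]
in two ways.

\subsection{The spin constraint}

\begin{prop}\label{prop:zero}
We have $u(\theta,\alpha)+\xi[\ov M(X_2;\beta)]\,u(\beta,\alpha)=0$.
\end{prop}

\begin{proof}
Consider the ends of the $3$-manifold $M(X_2;\alpha)$, whose action is less than $1/4$. On $Y_2$, a break can occur only at $\beta$ or $\theta$. On $Q_2$, it can occur only at $\zeta_\pm$, and it then removes action $1/16$. A break on $Y_2$ leaves action at most $\cs(\beta)<1/16$, so the two kinds cannot occur together. Nor can breaks at $\theta$ and $\beta$ occur together, since $M(\theta,\beta)=\emptyset$. There are thus three disjoint types of broken solution, each forming a compact set:
\begin{enumerate}
\item a point of $M(X_2;\beta)$ and a trajectory in $\breve M(\beta,\alpha)$;
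\item one of the connections of Lemma~\ref{lem:pert} and a trajectory in $\breve M(\theta,\alpha)$;
\item a solution with limits $\alpha$ and $\zeta_\pm$, and a trajectory from $\zeta_\pm$ to $\theta$ on $Q_2$.
\end{enumerate}
Truncate the ends $\iota$-invariantly and divide by $\iota$. This gives a compact $3$-manifold in $\ov\B(X_2;\alpha)$, so $\omega$ evaluates to zero on its boundary.

The boundary of type (1) is the union of tori $\ov M(X_2;\beta)\times\breve M(\beta,\alpha)$. By Proposition~\ref{prop:omega}(2), it contributes $\xi[\ov M(X_2;\beta)]\,u(\beta,\alpha)$.

By Lemma~\ref{lem:glue}, the boundary of type (2) is homologous to $\breve M(\theta,\alpha)\times\RP^1$. By our choice of trivialization of $\widetilde B$, the circles in the first factor are end loops. Since $\xi[\RP^1]=1$, the contribution is $u(\theta,\alpha)$.

The flip interchanges the ends labelled by $\zeta_+$ with those labelled by $\zeta_-$. Hence the boundary of type (3) lifts to $\B(X_2;\alpha)$. The lift is part of the boundary of the truncation of $M(X_2;\alpha)$, and so is orientable. By Proposition~\ref{prop:omega}(1), it contributes zero.
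\end{proof}

\subsection{The filtration constraint}

\begin{prop}\label{prop:count}
We have $\xi[\ov M(X_2;\beta)]=\#M(C;\theta,\beta)$.
\end{prop}

\begin{proof}
We evaluate $\xi$ on $\ov M(X';\beta)$ using the two decompositions in \eqref{eq:Xprime}.

First stretch $X'=X_2\cup Z$ along $Q_2$, with no perturbation on $Z$. A limit of (possibly broken) solutions contains a solution on $X_2$ with some limit $\rho$ on $Q_2$. This is followed by a chain of solutions on $\R\times Q_2$, $Z$ and $\R\times Q_3$ running from $\rho$ to $\theta$. Since $\Theta$ is flat on $Z$, the action of the chain is congruent to $\cs(\rho)$ modulo $1/2$. It is also at most $\cs(\beta)<1/16$. By Proposition~\ref{prop:Q}, it is zero. The chain is therefore a single flat connection on $Z$. This connection is $\Theta$, because $\pi_1(Q_3\setminus P)$ surjects onto $\pi_1(Z\setminus F)$.

By Lemma~\ref{lem:top}, $\Theta$ has $H^1=H^+=0$ on $Z$. Its stabilizer is the full stabilizer of $\theta$ on $Q_2$, so there is no gluing parameter. For a long neck, $M(X';\beta)$ is thus compact, regular, and $\iota$-equivariantly diffeomorphic to $M(X_2;\beta)$. For this first choice of data,
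\[
\xi[\ov M(X';\beta)]=\xi[\ov M(X_2;\beta)].
\]

Next stretch $X'=X_3\cup C$ along $Y_3$, and add a generic smaller perturbation. By Lemma~\ref{lem:neck}, for a long neck $M(X';\beta)$ is compact, and all of its points are obtained by gluing $B=M(C;\theta,\beta)$ to the connections of Lemma~\ref{lem:pert}. For this second choice of data, Lemma~\ref{lem:glue} gives
\[
\xi[\ov M(X';\beta)]=\xi[B\times\RP^1]=\#M(C;\theta,\beta).
\]

Finally, join the two choices by a generic path of metrics and small $\iota$-invariant perturbations, fixed on the ends. The parametrized moduli space is a surface. It cannot break on $Y_2$, since $M(\theta,\beta)=\emptyset$. It can break on $Q_3$, but only along a single trajectory from $\zeta_\pm$ to $\theta$. We have seen that no such broken solution exists at either end of the path. After truncation, the additional boundary is therefore a closed $1$-manifold. The flip interchanges its parts labelled by $\zeta_+$ and $\zeta_-$, so $\xi$ vanishes on its quotient. The two values of $\xi[\ov M(X';\beta)]$ consequently agree.
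\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If a positive multiple of $J$ bounded a smooth disk in an integer homology ball, then Propositions~\ref{prop:zero} and~\ref{prop:count} would give
\[
u(\theta,\alpha)+\#M(C;\theta,\beta)\,u(\beta,\alpha)=0.
\]
This contradicts Proposition~\ref{prop:one}. The statement for the other clasp follows by taking mirror images.
\end{proof}

\end{document}
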